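\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\dist}{\textnormal{\textsf{dist}}}
\newcommand{\val}{\textnormal{\textsf{val}}}
\newcommand{\rank}{\textnormal{\textsf{rank}}}
\newcommand{\nxt}{\textnormal{\textsf{next}}}
\newcommand{\St}{\textnormal{\textsf{St}}}
\newcommand{\plog}{\mathrm{polylog}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}

\begin{document}

\title{An $\tilde O\big(\sqrt{\log |T|}\big)$ Upper Bound for Steiner Point Removal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Steiner point removal (SPR) problem asks for a minor of a weighted graph $G$ whose vertex set is a given set $T$ of terminals, and whose distances approximate those of $G$ with small stretch.

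For general graphs, the optimal stretch was known to be $O(\log |T|)$ [Filtser, 2018] and $\Omega(\sqrt{\log |T|})$ [Chen--Tan, 2024; Chandrasekaran--Chekuri--Chen--Zhu, 2026]. We prove that stretch $\sqrt{\log |T|}\cdot(\log\log |T|)^{O(1)}$ is always achievable. This determines the optimal stretch up to a power of $\log\log |T|$.
\end{abstract}

\section{Introduction}

An instance of the Steiner point removal (SPR) problem consists of an undirected graph $G$ with positive edge lengths and a set $T\subseteq V(G)$ of $k$ \emph{terminals}. A solution with \emph{stretch} $\alpha$ is an edge-weighted minor $H$ of $G$ on vertex set $T$ that satisfies
\[
\dist_G(t,t')\le \dist_H(t,t')\le \alpha\cdot\dist_G(t,t')\qquad\text{for all }t,t'\in T.
\]

Gupta \cite{Gup01} introduced the problem and obtained stretch $8$ on trees, which is optimal \cite{CXKR06}. Constant stretch is now known for every proper minor-closed family \cite{CCLMST24}. For general graphs, Kamma, Krauthgamer and Nguyen \cite{KKN15} obtained $O(\log^5k)$, Cheung \cite{Che18} obtained $O(\log^2k)$, and Filtser \cite{Fil18} obtained $O(\log k)$.

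The first superconstant lower bound, $\Omega(\sqrt{\log k/\log\log k})$, is due to Chen and Tan \cite{CT24}, who posed the problem of closing the gap to $O(\log k)$. Chandrasekaran, Chekuri, Chen and Zhu \cite{CCCZ26} recently sharpened their bound to $\Omega(\sqrt{\log k})$. We show that the correct exponent of $\log k$ is the one in these lower bounds.

\begin{theorem}\label{thm:main}
There is a constant $c$ such that, for all large enough $k$, every graph with $k$ terminals has an SPR solution with stretch at most $\sqrt{\log k}\cdot(\log\log k)^c$.
\end{theorem}

Hence the worst-case stretch is $\tilde\Theta(\sqrt{\log k})$, and the theorem of Chen and Tan is optimal up to a power of $\log\log k$. We do not determine whether the stretch is exactly $\Theta(\sqrt{\log k})$. Our proof is existential, and we have not tried to optimize $c$.

\paragraph{Overview.}
Let $K=e^{\Theta(\sqrt{\log k})}$. Where at most $K^{O(1)}$ clusters compete for a path, random radii and the local lemma let us cut a representative path only $\tO(\log K)$ times. Where more clusters compete, we travel along a random spanner instead. Its routes have $O(\log k/\log K)$ edges, and it is so sparse that it can be laid on top of the clusters. Places where the spanner would be congested are clustered in an earlier stage. A schedule based on the binary representation of the stage number ensures that each short path interacts with few stages.

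Several ingredients come from earlier work. Exponentially shifted Voronoi partitions are due to Miller, Peng and Xu \cite{MPX13}, and Filtser \cite{Fil20} showed that they meet every small ball in few cells. Skipping between two visits of a path to a cluster is from \cite{KKN15}, and the freedom to reroute paths is central to \cite{CCLMST24}. Our spanner uses the greedy rule of Bodwin, Dinitz and Robelle \cite{BDR21}, with congestion limits added. Our repeated use of the local lemma adapts Beck's treatment of dangerous events \cite{Bec91}. The metric $\delta$ below is a discrete version of the quasihyperbolic metric \cite{GP76}.

\section{Preliminaries}

We assume that $G$ is connected and that $k$ is large. By \cite{KNZ14}, $G$ has a reweighted minor on $O(k^4)$ vertices that contains $T$ and preserves all terminal distances exactly. We may therefore assume $|V(G)|=O(k^4)$. Set
\[
n=k^5,\qquad \rho=\sqrt{\ln n},\qquad K=e^{\rho},\qquad q=\lceil\log_2\log_2 n\rceil,\qquad \eps=q^{-7}.
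\]
The notation $\tO(\cdot)$ hides factors $q^{O(1)}$, and $\plog$ stands for $(\log n)^{O(1)}$. Note that $n=K^\rho$, $\plog=K^{o(1)}$ and $\tO(\rho)=o(\ln n)$.

\subsubsection*{A scale-free metric.}

For a non-terminal $v$, let $D(v)=\dist_G(v,T)$, and call $h(v)=\ln D(v)$ its \emph{height}. Scale the edge lengths $\ell$ so that every edge is longer than $2n$. Give each edge $xy$ of $G-T$ the new length
\[
\delta(xy)=\ln\Big(1+\frac{\ell(xy)}{\min\{D(x),D(y)\}}\Big).
\]
Subdivide each edge with $\delta\le1$ into $\lceil2/\eps\rceil$ equal parts. Afterwards there are at most $n$ vertices, and $D>2n$ on non-terminals. Every edge of $G-T$ either is \emph{short}, meaning $\delta\le\eps$, or has $\delta>1$. The \emph{parent} of a non-terminal is the next vertex on a fixed shortest path from it to $T$.

\emph{From now on, walks lie in $G-T$, and ``length'' and ``distance'' refer to $\delta$}, unless we write $\ell$ or $\dist_G$. The following is immediate.

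\begin{observation}
The function $h$ is $1$-Lipschitz, and the edge from $v$ to a non-terminal parent $v'$ has length $h(v)-h(v')$. If $u,v$ are at distance $O(1)$, then $D(v)=\Theta(D(u))$ and $\dist_G(u,v)=O(D(u))$.
\end{observation}

\subsubsection*{Girth and probability.}

We use the standard \emph{girth bound}: a graph on $N$ vertices with no cycle of at most $2r$ edges has at most $N^{1+1/r}+N$ edges. We also use the following form of the Lov\'asz local lemma; see \cite{HSS11}.

\begin{lemma}\label{lem:lll}
Consider finitely many bad events determined by independent variables. For an event $E$, let $\Gamma(E)$ be the set of bad events other than $E$ that share a variable with $E$. Suppose that numbers $x_A\in(0,1)$ satisfy $\Pr[A]\le x_A\prod_{A'\in\Gamma(A)}(1-x_{A'})$ for every bad event $A$. Then with positive probability no bad event occurs. Conditioning on this multiplies the probability of any event $E$ by at most $\prod_{A\in\Gamma(E)}(1-x_A)^{-1}$.
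\end{lemma}

The next lemma bounds the number of near-ties in several races that share their clocks.

\begin{lemma}\label{lem:clocks}
Let $E_c$ be finitely many independent exponential variables of mean $1$. Fix $0<\beta\le1/2$, a threshold $\phi\in(0,\infty]$, and coefficients $a_{c,I}\in(0,\infty]$ for $I=1,\dots,m$. Assume that each $\tau_I=\min\{\phi,\min_c a_{c,I}E_c\}$ is finite. Call $c$ a \emph{winner} if $a_{c,I}E_c=\tau_I$ for some $I$. Let $U$ count the non-winners $c$ with $a_{c,I}E_c\le(1+\beta)\tau_I$ for some $I$. Then $\mathbb E[2^U]\le 2^{2\beta m}$.
\end{lemma}
\begin{proof}
We maintain a lower bound $b_c$ on each $E_c$, initially $0$. For $I=1,\dots,m$ in turn, raise a number $\tau$ from $0$ to $\tau_I$. Meanwhile, replace $b_c$ by $\max\{b_c,\tau/a_{c,I}\}$ for every unexposed $c$. If $b_c$ reaches $E_c$, then $c$ is exposed; it is a winner, and the phase ends.

By memorylessness, the unexposed differences $E_c-b_c$ are always independent exponentials of mean $1$. So, given the past, the increase of $\sum_cb_c$ in one phase is stochastically dominated by one such exponential. At the end, an unexposed $c$ is counted in $U$ only if $E_c\le(1+\beta)b_c$. These events are conditionally independent, with probabilities at most $\beta b_c$. Hence
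$\mathbb E[2^U]\le\mathbb E[e^{\beta\sum_cb_c}]\le(1-\beta)^{-m}\le2^{2\beta m}$.
\end{proof}

\subsubsection*{Growing cells.}

We build partitions by repeating the following operation. The non-terminals that have not yet been assigned are called \emph{free}. The \emph{free distance} $d_F$ is the distance in the subgraph they induce. We are given a $1$-Lipschitz function $g\le0$ and some free \emph{sources} $s$ with radii $r_s\ge-g(s)$. Define
\[
\val_s(v)=r_s-d_F(s,v)+g(v),\qquad \val(v)=\max_s\val_s(v).
\]
The \emph{core} is the set of free vertices with $\val(v)\ge0$. A \emph{zone with slack $\sigma$} is a set $Z$ of free vertices that contains the core, such that each $v\in Z$ is reached from some core vertex $x$ by a walk in $Z$ of length at most $g(v)-g(x)+\sigma$.

Let $d_Z$ be the distance inside $Z$. We assign each $v\in Z$ to the source that maximizes $r_s-d_Z(s,v)$, breaking ties by a fixed order. The vertices assigned to $s$ form its \emph{cell}. A nonempty cell contains $s$ and is spanned by a tree of shortest paths in $Z$ from $s$.

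\begin{observation}\label{obs:cell}
If $v$ is in the cell of $s$, then
$\val_s(v)\ge r_s-d_Z(s,v)+g(v)\ge\max\{\val(v),0\}-\sigma$.
If $v$ is also in the core, then $\val_s(v)=\val(v)$.
\end{observation}
\begin{proof}
Since $g$ is $1$-Lipschitz, a shortest free path to a core vertex from its best source stays in the core. This proves the claims for core vertices. For any other vertex of $Z$, append the walk given by the definition of slack.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

An \emph{owner map} is a map $f:V(G)\to T$ that fixes $T$ and has connected fibers. Contracting the fibers gives a minor $H$ of $G$, which is also a minor of the graph before subdivision. We give each edge $tt'$ of $H$ the weight $\dist_G(t,t')$, so that $\dist_H\ge\dist_G$. We will prove the following local statement.

\begin{lemma}\label{lem:main}
There is an owner map $f$ such that any non-terminals $u,v$ at distance at most $\eps$, possibly equal, satisfy
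\[
\dist_G(u,f(u))\le\tO(\rho)D(u)\qquad\text{and}\qquad\dist_H(f(u),f(v))\le\tO(\rho)D(u).
\]
\end{lemma}

To deduce Theorem \ref{thm:main}, it suffices to consider an $\ell$-shortest path between two terminals $t,t'$ that has no internal terminal. Cut its interior greedily into maximal subpaths of length at most $\eps$, and let $u_1,u_2,\dots$ be their first vertices. A path in $G$ from $u$ of $\ell$-length at most $\eps D(u)/2$ avoids $T$ and has length at most $\eps$. Therefore $\sum_aD(u_a)\le(2/\eps)\dist_G(t,t')$. Apply the second inequality of the lemma to each subpath, and the first to the non-terminal ends of the remaining edges. This gives $\dist_H(t,t')\le\tO(\rho)\dist_G(t,t')$.

The rest of the paper proves Lemma \ref{lem:main}. Sections \ref{sec:blocks} and \ref{sec:networks} construct tiny blocks and a collection of potential spanners. Sections \ref{sec:families} and \ref{sec:radii} cluster the graph. Section \ref{sec:minor} samples the spanners and defines $f$.

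\subsection{Blocks}\label{sec:blocks}

Let $\xi=1/\ln n$. We partition the non-terminals into \emph{blocks} $X$, each with a root $r(X)\in X$. We write $h(X)=h(r(X))$, and $p(X)$ for the parent of $r(X)$. The block containing $p(X)$, if there is one, is the \emph{parent block} of $X$. This defines the ancestors of $X$.

\begin{lemma}\label{lem:blocks}
There is a partition into blocks with the following properties.
\begin{itemize}
\item[(B1)] Each vertex of $X$ is joined to $r(X)$ by a path in $X$ of length at most $\xi/5$.
\item[(B2)] Every walk of length at most $1$ meets at most $L=\plog$ blocks.
\item[(B3)] The ancestors $X'$ of $X$ are lower than $X$, and $\sum_{X'}e^{h(X')}\le\plog\cdot e^{h(X)}$.
\item[(B4)] Let $X'$ be an ancestor of $X$ with $h(X)\le h(X')+1$. Any $x\in X'$ and $v\in X$ are joined, within the blocks from $X'$ to $X$, by a walk of length at most $h(v)-h(x)+4\xi/5$.
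\end{itemize}
\end{lemma}
\begin{proof}
Let $w=\xi/10$, $\lambda_1=3w^{-2}\ln n$ and $\lambda_0=1200\lambda_1\ln n$. Each operation below uses fresh exponentials $E_s$. With probability $1-o(1)$ they all satisfy $|\ln E_s|\le3\ln n$.

We first form an auxiliary partition into \emph{grains}. Grow cells with every non-terminal as a source, $g=0$, and $r_s=(3\ln n-\ln E_s)/\lambda_0$. The grains are these cells, and they have diameter at most $1/(100\lambda_1)$. If the grain of $s$ comes within distance $1/(10\lambda_0)$ of $v$, then $\val_s(v)\ge\val(v)-1/(5\lambda_0)$. Apply Lemma \ref{lem:clocks} to the numbers $e^{-\lambda_0\val_s(v)}$, with $m=1$, $\beta=1/2$ and $\phi=\infty$. By a union bound, we can arrange that every ball of radius $1/(10\lambda_0)$ meets $O(\log n)$ grains. Then every walk of length at most $1$ meets $\plog$ grains.

Now make all non-terminals free again, and process the layers $\{tw\le h<(t+1)w\}$ by increasing integer $t$. The sources for layer $t$ are its free vertices whose parents are not free. We use
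\[
g=\min\{h-(t+1)w,0\},\qquad r_s=-g(s)+w^2-(\ln E_s)/\lambda_1.
\]
Following parents from a free vertex of the layer leads to a source, so all such vertices are in the core. The zone is the union of the grains that meet the core. Its slack is at most $1/(50\lambda_1)\le w^2$. The nonempty cells become blocks, rooted at their sources.

Each grain is assigned in a single operation. By Observation \ref{obs:cell}, a source whose cell meets the grain has value within $0.06/\lambda_1$ of the best at a fixed vertex of the grain. As above, we can arrange in each operation that every grain meets $O(\log n)$ cells. This gives (B2).

Observation \ref{obs:cell} also bounds the length of the path from $r(X)$ to $v\in X$ by $\min\{w,h(v)-h(X)\}+3w^2$. This gives (B1). The root of a parent block lies in an earlier layer, which gives (B3). For (B4), walk from $x$ to $r(X')$, and then follow root paths and parent edges to $v$. At most $1/w+2$ blocks are used, so the length is at most $h(v)-h(x)+4w+3w^2(1/w+2)\le h(v)-h(x)+8w$.
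\end{proof}

\subsection{Networks}\label{sec:networks}

\begin{lemma}\label{lem:network}
For every set $A$ of blocks there exist:
\begin{itemize}
\item a graph $N$ on $A$, each edge $e=ab$ of which has a path $P_e$ of length at most $1$ from $r(a)$ to $r(b)$;
\item for each $a\in A$, a \emph{star} $\St(a)\supseteq a$, which is a union of blocks and induces a subgraph of diameter at most $3$;
\item a set $Y$ of $O(|A|/K^2)$ blocks, each within distance $1$ of the root of a member of $A$.
\end{itemize}
They have the following properties.
\begin{itemize}
\item[(N1)] Let $a,b\in A$ have roots joined by a walk of length at most $1$ that avoids the blocks of $Y$. Let $S$ contain $a$, $b$, and each other member of $A$ independently with probability $K^{-14}$. With probability at least $1/2$, $N[S]$ has an $a$--$b$ path with at most $2\lceil\rho\rceil$ edges.
\item[(N2)] The degrees of $N$ are at most $2K^{17}$, and each star has at most $K^6$ blocks.
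\item[(N3)] Each block meets at most $2K^{20}$ paths $P_e$ and lies in at most $2K^6$ stars. A block outside $\St(a)$ meets fewer than $K^{12}$ paths of edges at $a$.
\end{itemize}
\end{lemma}
\begin{proof}
Start with no edges and with $\St(a)=a$. At any time, let $Y$ consist of the blocks that have degree at least $K^{17}$, meet at least $K^{20}$ paths, or lie in at least $K^6$ stars. While some pair $a,b$ violates (N1), insert the edge $e=ab$ with a path $P_e$ that avoids $Y$. If a block outside $\St(a)$ now meets at least $K^{12}$ paths at $a$, add all blocks met by $P_e$ to $\St(a)$. Do the same for $b$.

No pair is inserted twice, so the process stops with (N1) satisfied. The degree bound and (N3) hold by construction. The star of $a$ is enlarged at most $L\deg(a)/K^{12}$ times, so it has at most $1+L^2\deg(a)/K^{12}\le K^6$ blocks.

To count edges, sample each member of $A$ with probability $K^{-14}$. Call an edge \emph{critical} if its ends are sampled and are not joined by a sampled path of at most $2\lceil\rho\rceil$ earlier edges. Every edge is critical with probability at least $K^{-28}/2$. By the girth bound, the number of critical edges is at most $2K$ times the sample size. Hence $|E(N)|\le4K^{15}|A|$.

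The stars therefore have $O(L^2K^3|A|)$ blocks in total. The three rules defining $Y$ contribute $O(K^{-2}|A|)$, $O(LK^{-5}|A|)$ and $O(L^2K^{-3}|A|)$ blocks respectively.
\end{proof}

Choose $i_{\max}$ so that all heights are at most $i_{\max}\rho$, and put $Y_{i_{\max}+1}=\emptyset$. For $i=i_{\max},\dots,0$, we define sets $A_i$ and $Y_i$ as follows. A block $X$ is in $A_i$ if $h(X)>(i-1)\rho$ and at least one of the following holds:
\[
h(X)\le i\rho,\qquad X\in Y_{i+1},\qquad X\text{ is an ancestor of a block of }Y_{i+1}.
\]
For each integer $s$, apply Lemma \ref{lem:network} to $\{a\in A_i: s\le h(a)<s+3\}$. We call the resulting graph the \emph{network} $N_{i,s}$. Let $Y_i$ be the union over $s$ of the resulting sets $Y$.

Write $\mu(A)=\sum_{a\in A}e^{h(a)}$. We have $\mu(Y_i)=O(K^{-2})\mu(A_i)$, so (B3) gives $\mu(A_i)\le nK^i+\plog\cdot K^{-2}\mu(A_{i+1})$. By induction, $\mu(A_i)\le2nK^i$. In particular $A_0=\emptyset$, hence $Y_1=\emptyset$, and
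\begin{equation}\label{eq:window}
(i-1)\rho<h(a)\le i\rho+\rho^2+1\qquad\text{for all }a\in A_i.
\end{equation}

\subsection{Families}\label{sec:families}

Make all non-terminals free again. We now partition them into connected \emph{families}. Let $M=\lceil K^{15}\rceil$ and $\Lambda=q^3\eps$. A vertex or block is in \emph{band} $j$ if its height is in $[j\eps,(j+1)\eps)$.

A \emph{step} grows cells from a nonempty set of sources, with radii in $[2\eps,7\eps]$. We choose the radii in Section \ref{sec:radii}; everything in this section holds for every choice. Each source either is the \emph{founder} of a new family, or has an \emph{anchor}, which is a neighbor in an existing family. Its cell joins that family. There are two kinds of steps.
\begin{itemize}
\item In a \emph{plain step}, $g=0$, and the zone is the union of the blocks that meet the core.
\item In a \emph{repair step for band $b$}, the sources lie in band $b$, and $g=\min\{h-(b+1)\eps,0\}$. The zone starts as the union of the blocks that meet the core. We then repeatedly add any free block $X$ of band at most $b$ for which $p(X)$ is in the zone.
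\end{itemize}
By (B1) and (B4), both zones have slack $\xi$. So every cell has radius at most $8\eps$ around its source. The free set is always a union of blocks.

The cell trees and the anchor edges form a spanning tree of each family. The \emph{family path} of $v$ is the path in this tree from $v$ to the founder. The \emph{rank} of a family, and of each of its vertices, is the band of its founder. Terminals have rank $-\infty$.

A free block $X$ is \emph{faulty} if $p(X)$ is assigned and has rank at least the band of $X$. The procedure \textsc{Repair} scans the bands in increasing order. For band $b$, it performs a repair step whose sources are the roots of the faulty blocks $X$ of that band, anchored at the vertices $p(X)$. After this step no block of band at most $b$ is faulty. Hence no block is faulty when \textsc{Repair} ends.

Let $2^{\nu(i)}$ be the largest power of $2$ that divides $i$. For $i=1,\dots,i_{\max}$, \emph{stage} $i$ proceeds as follows. Steps without sources are skipped.
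\begin{enumerate}
\item Perform five plain steps. In each of them, the sources are all free vertices that have a short edge to a vertex assigned in a stage later than $i-2^{\nu(i)}$, including the current stage. That vertex is the anchor. Then call \textsc{Repair}.
\item For each band $j$, in increasing order, perform \emph{round} $(i,j)$. Its \emph{candidates} are the roots of the free blocks $X\in A_i$ of band $j$ for which $p(X)$ is not free. A candidate is \emph{heavy} if at least $M$ candidates lie within free distance $\Lambda$ of it. These notions refer to the start of the round.
\begin{enumerate}
\item Take a maximal set of heavy candidates at pairwise free distance more than $11\Lambda$. In one plain step, they found \emph{hub} families.
\item Perform $11q^3$ plain steps. The sources are all free vertices that have a short edge to a vertex assigned in this round, which is the anchor.
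\item In one plain step, all candidates that are still free found \emph{light} families.
\item Call \textsc{Repair}.
\end{enumerate}
\end{enumerate}
No block is faulty when a round starts. So only families founded in a round grow during it, and \emph{the parent of a founder has smaller rank than the founder's family}.

\begin{observation}\label{obs:cover}
After stage $i$, every block of $A_i$ is assigned. Hence so is every block of $Y_{i+1}$ and every block of height at most $i\rho$.
\end{observation}
\begin{proof}
Use induction over the rounds. Suppose that $X\in A_i$ is a lowest block of band $j$ that is free after round $(i,j)$. Its parent block, if it exists, belongs to $A_i$ or has height at most $(i-1)\rho$. So $p(X)$ is not free. If this was true before the round, then $r(X)$ was a candidate and has been assigned. Otherwise $p(X)$ has rank $j$, and $X$ is faulty. Both cases are impossible.
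\end{proof}

\begin{observation}\label{obs:hub}
A hub family contains $M$ candidates that were within free distance $\Lambda$ of its founder. No heavy candidate founds a light family.
\end{observation}
\begin{proof}
Measure free distances at the start of the round. Each step of (b) advances by at least $2\eps$ along any walk of short edges from a founder, and by at most $9\eps$ along a family path. After $q^3$ steps, the ball of radius $\Lambda$ around a founder is assigned, to families whose founders are within $10\Lambda+8\eps\le11\Lambda$ of it. So the ball lies in the founder's own family. After $11q^3$ steps every heavy candidate is assigned, by maximality in (a).
\end{proof}

\begin{lemma}\label{lem:paths}
All anchor edges are short. Every family path, even when extended by an anchor edge, has length at most $1/10$. In a light family it has length $O(q^2\eps)$.
\end{lemma}
\begin{proof}
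We use induction over the steps, and follow such a path outwards from a founder of rank $j$. The stage changes only in item 1, and then $\nu$ strictly increases. By Observation \ref{obs:cover}, a vertex that is free during stage $i$ has height more than $(i-1)\rho-1$. Together with \eqref{eq:window} and the induction hypothesis, this confines the stages on the path to an interval of $2\rho\le2^q$ integers. At most one integer in such an interval has $\nu\ge q$. So the path involves at most $q+1$ stages. The number $m$ of its plain steps is thus $O(q)$ for a light family and $O(q^3)$ for a hub family.

Call $(j+1)\eps-h(v)$ the \emph{depth} of $v$. A plain step increases the depth by at most $9\eps$. Consecutive repair steps on the path belong to one call of \textsc{Repair}, since each call leaves no faulty block. Suppose that such a run starts from an anchor of depth $d$. Its sources are higher than this anchor, and lie in distinct bands that are at most $j$. So the run has at most $d/\eps+1$ steps, and it stays at depth at most $d+8\eps$.

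All depths are therefore $O(m\eps)<1$. An anchor edge of a repair step is a parent edge, so its length is at most the depth of the anchor, and it is short. The path has $O(m^2)$ steps, each contributing at most $9\eps$. The bounds follow from $\eps=q^{-7}$.
\end{proof}

In particular, $D(v)=\Theta(e^{\eps\cdot\rank(v)})$. The next lemma is the purpose of the schedule in item 1.

\begin{lemma}\label{lem:few}
Each stage has $\plog$ steps. For each non-terminal $v$:
\begin{itemize}
\item[(a)] only $\tO(\rho)$ steps have a source within distance $1$ of $v$;
\item[(b)] at most $R=\tO(1)$ steps begin with $v$ free and within free distance $9\eps$ of a source.
\end{itemize}
\end{lemma}
\begin{proof}
The sources of stage $i$ have heights in $[(i-1)\rho-1,\,i\rho+\rho^2+2]$. The sources of round $(i,j)$ have heights within $1$ of $j\eps$. So a stage has $\plog$ steps, and only $\tO(1)$ of them have a source within distance $1$ of $v$. Moreover, the stages that contain such a step lie in an interval of $2\rho$ integers. This proves the first claim and (a).

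For (b), let $i_1<\dots<i_r$ be the stages that contain such steps, and put $i'=i_a+2^{\nu(i_a)}$. During stage $i_a$, a free walk of length at most $9\eps$ joins $v$ to a source, and that source is then assigned. Since $i_a>i'-2^{\nu(i')}$, every assigned vertex of this walk can serve as an anchor in item 1 of stage $i'$. So $v$ is assigned by the end of those five steps, and $i_r\le i'$.

Every integer strictly between $i_a$ and $i'$ has smaller $\nu$ than $i_a$. Hence $\nu(i_1)>\dots>\nu(i_{r-1})$, which gives $r\le q+2$.
\end{proof}

\subsection{Choosing the radii}\label{sec:radii}

Two hub families founded in stage $i$ are \emph{twins} if their founders are joined by a walk of length at most $1/2$ that was free at the start of stage $i$. The networks will later connect twins. In this section we prove the following.

\begin{lemma}\label{lem:route}
The radii can be chosen so that any non-terminals $u,v$ at distance at most $\eps$ are joined by a \emph{route}: a sequence of $\tO(\rho)$ vertices, all at distance $O(1)$ from $u$, in which consecutive vertices share a short edge, lie in the same family, or lie in twin families. The last option is used only $\tO(1)$ times.
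\end{lemma}

\subsubsection*{Links.}

Consider the start of a step, when its sources are known but its radii are not. A \emph{port} of a family $C$ is a free vertex that is a source for $C$ or has a short edge to $C$. A \emph{link} from $C$ to $C'$ is a free walk of length at most $17\eps$ from a port of $C$ to a port of $C'$.

Each light family forms a \emph{class} by itself, and all hub families founded in one stage form one class. The \emph{type} of a link is the ordered pair of the classes of its two families. In every step we \emph{select} a maximal set of links in which any two links of the same type start at free distance more than $1000\eps$ from each other.

\begin{observation}\label{obs:density}
For each vertex $z$, at most $K^{31}$ links in total are selected at a time when they have a vertex within free distance $300\eps$ of $z$.
\end{observation}
\begin{proof}
Such links from one step have distinct types, and their ports are within free distance $317\eps$ of $z$. By Lemma \ref{lem:paths}, Observation \ref{obs:cover} and \eqref{eq:window}, both the step and the founding of the two families lie in an interval of $O(\rho)$ stages determined by $h(z)$. So only $\plog$ steps, founding rounds and hub classes are involved.

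Fix a step and a founding round. The founders of the light families involved are joined to $z$ by walks of length $O(q^2\eps)\le\Lambda/2$ that were free at the start of that round. These founders were not heavy, so there are fewer than $M$ of them. The total number of links is at most $\plog\cdot M^2\le K^{31}$.
\end{proof}

Set
\[
\beta=\frac1{4R},\qquad\lambda=\frac{1000\rho}{\eps},\qquad\zeta=\frac{\beta}{10\lambda},\qquad W=K^{32}.
\]
Note that $\xi\le\zeta$. For each selected link we maintain a tree whose edges are segments of the link. Initially, we mark $\tO(\rho)$ positions of the link, including both ends, so that the interior of each segment between consecutive marks has length at most $\zeta$. The marks are the initial nodes. The interior of a segment of the tree, if it contains a vertex, is called a \emph{piece}.

We update the tree after every step. While some segment has an assigned interior vertex, say in the family $C$, we cut it there into two segments that end at a node $C$. If $C$ is not yet a node, it becomes one. Otherwise exactly one of the two new segments lies on a cycle, and we discard that segment.

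Thus all pieces are free between steps, and each new piece is contained in an old one. A cut increases the number of segments only if it creates a node. When all stages have ended, no piece remains, so every segment is a single short edge.

\subsubsection*{Tickets.}

In a step, each piece within free distance $3\eps$ of a source places one \emph{ticket} $c$ at such a source. This includes the pieces of the links just selected. The ticket has radius $r_c=6.5\eps-(\ln E_c)/\lambda$, where $E_c$ is exponential of mean $1$. It is \emph{legal} if $r_c\in[6\eps,7\eps]$; we will only use outcomes in which all tickets are legal. The radius of a source is the largest radius of its tickets, or $2\eps$ if it has none. We define $\val_c$ like $\val_s$, using $r_c$. Ties between tickets have probability zero.

A source without a ticket takes no vertex $v$ of a piece. Indeed, it would be within free distance $3\eps$ of $v$. The piece would then have a ticket with $\val_c(v)\ge3\eps-\zeta+g(v)>2\eps+\xi+g(v)$, contradicting Observation \ref{obs:cell}.

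Fix a selected link $e$. A piece is \emph{near} if it is within free distance $8\eps$ of a source; other pieces are unaffected by the step. The \emph{variables of $e$} are the $E_c$ of the tickets within free distance $8\eps$ of its pieces. Suppose that $e$ has $m\ge1$ near pieces $I$, and fix a vertex $v_I$ in each. Apply Lemma \ref{lem:clocks} to the variables of $e$, with
\[
a_{c,I}E_c=e^{-\lambda\val_c(v_I)},\qquad\phi=e^{-2\lambda\zeta}.
\]
This defines a count $U$. Put
\[
Z_e=2^{U-2\beta m}+W^5\cdot\mathbf 1[\text{some variable of $e$ gives an illegal ticket}].
\]
The \emph{weight} of $e$ is the product of $Z_e/\ln^2n$ over the steps so far in which $e$ had a near piece.

\begin{observation}\label{obs:nodes}
If all tickets so far are legal and $e$ has weight at most $W^{12}$, then its tree has $\tO(\rho)$ nodes, and it has had $\tO(\rho)$ pieces in total.
\end{observation}
\begin{proof}
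Consider one step. Values vary by at most $2\zeta$ along a piece. So if a ticket wins $I$, then all of $I$ is assigned, and $v_I$ goes to the source of that ticket. We cut at these vertices $v_I$ first. This creates at most $m$ nodes, and these pieces leave no piece behind.

By Observation \ref{obs:cell}, a source that takes a vertex of $I$ has a ticket with
$a_{c,I}E_c\le e^{7\lambda\zeta}\tau_I\le(1+\beta)\tau_I$.
So at most $U$ further nodes are created. Each near piece is replaced by at most one piece, plus one for each of these further nodes created in it.

Give a piece the budget $R$, minus the number of steps in which it or a piece it descends from was near. Budgets are nonnegative by Lemma \ref{lem:few}(b). A step lowers the total budget by at least $m-RU$. Summing over the steps gives $\sum m\le\tO(\rho)+R\sum U$. The weight bound and Lemma \ref{lem:few}(a) give $\sum U\le2\beta\sum m+\tO(\rho)$. Since $2\beta R=1/2$, we conclude that $\sum(m+U)=\tO(\rho)$.
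\end{proof}

A separate application of the local lemma in each step would lose a factor $W^{O(1)}$ in weight per step. The next lemma loses this factor only once.

\begin{lemma}\label{lem:online}
The variables can be chosen so that all tickets are legal and all weights always remain at most $W^{12}$.
\end{lemma}
\begin{proof}
We define a random process that maintains these properties until it aborts, and show that it does not always abort. In particular, Observation \ref{obs:nodes} is available at the start of each step.

\emph{Dependencies.} Two selected links are \emph{adjacent} if, when the later one is selected, it has a vertex within free distance $16\eps$ of a current piece of the other. For links selected together, either may play the role of the later one. Free distances only grow and pieces only shrink, so links that share a variable are adjacent.

A link is a \emph{child} of a vertex $z$ if, when it is selected, it has a vertex within free distance $200\eps$ of $z$. It is a child of an earlier link if the same holds for some vertex $z$ of a current piece of that link. By Observations \ref{obs:density} and \ref{obs:nodes}, every link has at most $W$ neighbors, and every link or vertex has at most $W$ children. The \emph{list} of $z$ consists of its descendants within four generations, in order of selection. It has at most $W^5$ entries. A link can enter a list only when it is selected, before any of its variables is drawn.

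All links within three adjacencies of a link $e_0$ lie in the list of the first vertex $z$ of $e_0$. To see this, take a path $e_0,\dots,e_a$ of adjacent links with $a\le3$. Let $b<a$ be the largest index for which $e_b$ was selected in an earlier step than $e_a$. When $e_a$ is selected, the links $e_{b+1},\dots,e_a$ and the walks witnessing the adjacencies from $e_b$ onwards are all free. So $e_a$ is a child of $e_b$. If there is no such $b$, then $e_a$ is likewise a child of $z$. The claim follows by induction on $a$.

\emph{The process.} A link becomes \emph{dangerous} when its weight first reaches $W^6$. We handle newly dangerous links one at a time. Such a link joins the \emph{group} of an adjacent leader if there is one, and otherwise becomes the \emph{leader} of a new group. Thus leaders are pairwise non-adjacent, and a group has at most $W+1$ members. We abort if some list contains $s=\lceil\ln n\rceil$ leaders.

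In a step, call a link \emph{active} if it has a near piece. An active link has at most $W^2$ variables, and each gives an illegal ticket with probability at most $2K^{-500}$. Together with Lemma \ref{lem:clocks}, this gives $\mathbb E[Z_e]\le2$. We draw the variables conditioned on avoiding the following bad events.
\begin{itemize}
\item For each active link $e$, the event $Z_e>W^4$. It has probability at most $2W^{-4}$, and we set $x=W^{-3}$.
\item For each group, the event that its total weight increases. By Markov's inequality it has probability at most $2/\ln^2n$, and we set $x=4/\ln^2n$.
\end{itemize}
A link or a group shares variables with at most $(W+1)^2$ events of the first kind. By the claim about lists, it shares variables with fewer than $s$ events of the second kind. The product of $1-x$ over all these events is at least $1/2$, so Lemma \ref{lem:lll} applies.

All tickets are then legal. A link has weight at most $W^{10}$ when it becomes dangerous, and the total weight of a group increases only when a link joins it. So all weights stay below $W^{12}$.

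\emph{The probability of aborting.} Fix $z$ and $s$ positions in its list. Consider the product of the weights of the links in these positions. An empty position counts as $1$, and a weight is frozen once its link is dangerous. Set the product to $0$ if two of the links are adjacent.

Suppose that $r$ unfrozen, pairwise non-adjacent links among these are active in a step. Their variables are disjoint. By Lemma \ref{lem:lll}, conditioning increases the expectation of a nonnegative function of these variables by a factor of at most $2^r$. So the product is multiplied in expectation by at most $(4/\ln^2n)^r\le1$. It is therefore a nonnegative supermartingale that starts at $1$.

If all $s$ links become leaders, the product reaches $W^{6s}$. Hence the process aborts with probability at most $n\cdot W^{5s}\cdot W^{-6s}<1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:route}]
Choose the radii by Lemma \ref{lem:online}. Consider any link, selected or not, between families $C,C'$ that end up nonempty. Some link of the same type was selected in the same step and starts within free distance $1000\eps$ of it. By Lemma \ref{lem:paths}, its two families are equal to, or twins of, $C$ and $C'$ respectively. Its ends lie in these families or have short edges to them. Its final tree has $\tO(\rho)$ nodes. So any vertex of $C$ is joined to any vertex of $C'$ by a sequence of the required form that uses twins at most twice.

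It remains to connect the families of $u$ and $v$ by $\tO(1)$ links and short edges. Let $P$ be a $u$--$v$ path of length at most $\eps$. Start at $x=u$, and let $\sigma$ be the step that assigned $x$. Let $y$ be the first vertex after $x$ on $P$ that was assigned before $\sigma$, if there is one. Let $x'$ be the last vertex before $y$ that was assigned in $\sigma$.

The subpath from $x$ to $x'$, extended at both ends to the sources of their cells, is a link of step $\sigma$. The vertices strictly between $x'$ and $y$, if there are any, form a link of the next step. This connects the families of $x$ and $y$, and we continue from $y$.

Every step $\sigma$ encountered in this way assigns a vertex that is joined to $u$ by a free subpath of $P$. By Lemma \ref{lem:few}(b), there are at most $R$ such steps. We end at a vertex assigned in the earliest step that touches $P$. Do the same from $v$, and connect the two final vertices by one more link of that step.
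\end{proof}

\subsection{Constructing the minor}\label{sec:minor}

From now on, the families are fixed, and so is one route for each pair in Lemma \ref{lem:route}. Let $\nxt(v)$ be the vertex after $v$ on its family path, or the parent of $v$ if $v$ is the founder of its family. The \emph{spine} of $v$ is its family path followed by the founder's parent. Its last vertex has smaller rank than $v$.

The \emph{trail} of $v$ consists of the vertices among $v,\nxt(v),\nxt(\nxt(v)),\dots$ of rank at least $\rank(v)-q/\eps$. It is made of $\tO(1)$ family paths, so it meets $\plog$ blocks. The \emph{center} of a vertex set is its vertex of least rank, with ties broken by a fixed order. The rank of the set is the rank of its center.

A \emph{label} is a vertex of a network $N_{i,s}$. Copies of one block in different networks are different labels. By \eqref{eq:window}, there are at most $n^2$ labels, and each block meets the stars and paths of only $O(\rho)$ networks. We sample every label independently with probability $\pi=10K^{-14}\ln n$. A star is sampled if its label is, and a network edge is sampled if both of its ends are.

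\subsubsection*{The sample is locally sparse.}

Let $B$ be a set of at most $\ln n$ non-terminals. An \emph{exploration} from $B$ builds a set of at most $\ln n$ \emph{known} labels, starting from the empty set. A star is known if its label is, and an edge is known if both of its ends are. The \emph{test paths} are:
\begin{itemize}
\item the paths $P_e$ of the known edges;
\item the trails of the vertices of $B$, of the roots of known labels, and of the centers of known stars;
\item for each known edge $e$, the trails of the centers of the maximal subpaths of $P_e$ that avoid all known stars.
\end{itemize}
A \emph{test block} is a block that meets a test path. There are $\plog$ test blocks. Each move of the exploration adds one or two unknown labels, and is of one of three kinds.
\begin{itemize}
\item A \emph{start move} adds an arbitrary label.
\item An \emph{optional move} adds the unknown ends of an edge whose path meets a known star.
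\item A \emph{forced move} adds a label whose star meets a test block or a known star. Alternatively, it adds the unknown ends of an edge whose path meets a test block outside the stars of both of its ends.
\end{itemize}

\begin{lemma}\label{lem:sample}
There is a sample with the following properties.
\begin{itemize}
\item[(a)] Any two twin families contain the roots of two sampled labels, one in each family, that are joined in some network by a path of at most $2\lceil\rho\rceil$ sampled edges.
\item[(b)] Let $B$ be a singleton or the vertex set of one of the fixed routes. Any exploration from $B$ that uses only sampled labels, and has $x$ start moves and $y$ optional moves, has fewer than $10(\rho x+y+\rho)$ forced moves.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let the twins be founded in stage $i$. By Observation \ref{obs:hub}, each contains the roots of $M$ blocks of $A_i$. Any two of these roots are joined by a walk of length at most $1$ that was free at the start of stage $i$. Such a walk avoids $Y_i$, by Observation \ref{obs:cover}. All these blocks belong to one network $N_{i,s}$.

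Each of the two sets of $M$ labels contains a sampled label, except with probability $e^{-K}$. The sample dominates the union of $\lfloor10\ln n\rfloor$ independent samples of rate $K^{-14}$. So, given that two labels satisfying the hypothesis of (N1) are sampled, they lack the required path with probability at most $n^{-6}$. A union bound shows that (a) holds with probability $1-o(1)$.

(b) Give a move that adds $r$ labels the value $\pi^r$. We bound the total value of the available moves of each kind, in any state, using (N2) and (N3). The start moves have total value at most $n^2$.

There are $\plog\cdot K^{17}$ edges with a known end. There are $\plog\cdot K^{26}$ edges whose paths meet a known star. So the optional moves have total value at most $\plog\cdot(K^{17}\pi+K^{26}\pi^2)\le K^4$.

A forced move can use one of $\plog\cdot K^{12}$ stars, one of $\plog\cdot K^{12}$ edges with one known end, or one of $\plog\cdot K^{20}$ edges with no known end. So the forced moves have total value at most $\plog\cdot(K^{12}\pi+K^{20}\pi^2)\le K^{-1}$.

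The available moves depend only on $B$ and the known labels, and not on the sample. Hence a sampled exploration with $x$ start moves, $y$ optional moves and $z$ forced moves exists with probability at most $3^{x+y+z}n^{2x}K^{4y-z}$. For $z\ge10(\rho x+y+\rho)$, this is at most $K^{-z/2}\le n^{-5}$. Take a union bound over the $O(n^2)$ sets $B$ and the $\plog$ triples $(x,y,z)$.
\end{proof}

Fix such a sample. From now on, explorations use only sampled labels. An exploration is \emph{closed} if no forced move is available. Suppose that it has $\tO(1)$ start moves and $\tO(\rho)$ optional moves. By (b), making forced moves closes it with $\tO(\rho)$ known labels, well before the limit $\ln n$ is reached.

\subsubsection*{Parts and owners.}

Given a collection of connected subgraphs of diameter at most $3$, we partition their union into connected \emph{parts} as follows. Process the ranks $j$ in increasing order. First, each center of a rank-$j$ subgraph that is not yet in a part starts a new part. We call that vertex the center of the part, and $j$ its rank. Then we extend the parts to all vertices of the rank-$j$ subgraphs, along a shortest-path forest in the union of these subgraphs.

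Each part lies in one component of the union of the collection, and all its vertices have rank at least that of the part. Each extension uses paths of length at most $3$. Summing a geometric series over the ranks shows that a vertex $v$ in a part with center $z$ satisfies
\begin{equation}\label{eq:part}
\dist_G(v,z)=O(D(v)/\eps).
\end{equation}

We first apply this procedure to the sampled stars, obtaining the \emph{star parts}. A \emph{fragment} is a maximal subpath of $P_e$, for a sampled edge $e$, that avoids all sampled stars. Its two neighbors on $P_e$ lie in star parts, so we may view it as an edge between star parts. Scan the fragments by increasing rank. \emph{Keep} a fragment unless its two star parts are equal or are already joined by at most $2q$ kept fragments. By the girth bound, any $N\le2^q$ star parts span at most $3N$ kept fragments. Finally, apply the procedure to the kept fragments, obtaining the \emph{fragment parts}. They are disjoint from the star parts.

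We now define $f$, starting from $f(t)=t$ and proceeding by increasing rank $j$. When we reach $j$, all parts of smaller rank have owners, and so do all vertices of smaller rank that lie outside parts. Form a digraph on the parts of rank $j$, with an arc $Q\to Q'$ if $Q'$ meets the spine of the center of $Q$. Process these parts in increasing order of the number of parts reachable from them.

If the current part $Q$ has no owner, let $y$ be the first owned vertex on the spine of its center. Give the owner $f(y)$ to all earlier vertices of this spine, and to all parts that contain one of them. Call $y$ the \emph{exit} of these parts. Each such part $Q'$ is reachable from $Q$, and by the processing order it reaches at least as many parts as $Q$ does. Hence \emph{$Q$ is reachable from $Q'$}. Finally, each remaining vertex of rank $j$ receives the owner of the first owned vertex on its spine. The fibers of $f$ are connected.

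The \emph{chain} of $v$ starts at $v$. From a vertex $x$ outside all parts it moves to $\nxt(x)$, and from a vertex in a part it moves to the exit of that part. Along the chain the owner is constant, the rank never increases, and no part is visited twice. The chain ends at $f(v)$. By \eqref{eq:part} and Lemma \ref{lem:paths},
\begin{equation}\label{eq:chain}
\dist_G(v,f(v))=O(1/\eps)\cdot\Big(D(v)+\sum_xD(x)\Big),
\end{equation}
where $x$ ranges over the vertices of the chain that lie in parts.

Consider a closed exploration from $B$. Call a part \emph{known} if it is contained in a union of known stars, or in a union of kept fragments of known edges. Call a vertex \emph{explored} if it lies in a known part, or on the family path of a vertex of $B$ or of the root of a known label.

\begin{observation}\label{obs:known}
In a closed exploration, there are at most four times as many known parts as known labels. Every part that meets a test path is known. If $v$ is explored, then every part that its chain visits at a vertex of rank at least $\rank(v)-q/\eps$ is known.
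\end{observation}
\begin{proof}
Every sampled star that meets a test path or a known star is known. Stars are unions of blocks, so every fragment that meets a test path belongs to a known edge. The paths of known edges are themselves test paths. It follows that every part meeting a test path is known, and that the trail of the center of every known part is a test path.

There are at most as many known star parts as known labels. The kept fragments of known edges join known star parts, so there are at most three times as many of them. This gives the count.

Every part reachable from a known part in the digraph of its rank is known. Hence the exit of a known part lies on the spine of the center of a known part of the same rank. By induction, every vertex of the chain in the stated range of ranks lies on a test path or in a known part.
\end{proof}

Apply this with $B=\{v\}$ and forced moves only. By Lemma \ref{lem:sample}(b), every chain visits $O(\rho)$ parts within any $q/\eps$ consecutive ranks. So \eqref{eq:chain} gives $\dist_G(v,f(v))\le\tO(\rho)D(v)$, which is the first inequality of Lemma \ref{lem:main}.

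Moreover, the ranks below $\rank(v)-q/\eps$ contribute only $O(\rho e^{-q})D(v)=O(D(v))$ to the sum in \eqref{eq:chain}. Therefore, in any closed exploration, every explored vertex $v$ satisfies
\begin{equation}\label{eq:owner}
\dist_G(v,f(v))\le\tO(1)\cdot D(v)\cdot\big(1+\kappa(f(v))\big),
\end{equation}
where $\kappa(t)$ is the number of known parts owned by $t$.

\subsubsection*{Completing the proof.}

Let $u,v$ be at distance at most $\eps$, and let $B$ be the vertex set of their route. For each of the $\tO(1)$ pairs of twins on the route, take the network path given by Lemma \ref{lem:sample}(a). Make its labels known by one start move and $O(\rho)$ optional moves. Then close the exploration. The labels of one network have heights in an interval of length $3$, so these paths stay at heights $h(u)\pm O(1)$.

For each network path, concatenate the paths $P_e$ of its edges, and skip the portions between repeated visits to a star part. What remains is a sequence of $\tO(\rho)$ known star parts, in which consecutive parts are joined by a short edge or a fragment.

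Replace each fragment that was not kept by at most $2q$ kept fragments of no larger rank, and traverse these in order. Each of them leaves a known star part, so at most one optional move makes its edge known. After each such move, close the exploration again. In total we use $\tO(\rho)$ optional moves, so the final exploration has $\tO(\rho)$ known labels and known parts.

Finally, realize each move inside a family by two family paths that meet at the founder. We obtain a sequence of explored vertices from $u$ to $v$, all with $D=O(D(u))$, in which consecutive vertices share a short edge or a part. A vertex on one of these family paths has the same owner as the next part on that path, or as the founder if there is no such part. So the sequence has only $\tO(\rho)$ distinct owners.

These owners form a walk from $f(u)$ to $f(v)$ in $H$. Extract a simple path $t_0,\dots,t_z$ from it. Each edge of this path comes from a short edge between two explored vertices with $D=O(D(u))$. Every part has exactly one owner, so \eqref{eq:owner} gives
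\[
\dist_H(f(u),f(v))\le\tO(1)\cdot D(u)\cdot\sum_{a=0}^{z}\big(1+\kappa(t_a)\big)\le\tO(\rho)\cdot D(u).
\]
This proves Lemma \ref{lem:main}, and with it Theorem \ref{thm:main}. \qed

\begin{thebibliography}{CCLMST24}

\bibitem[Bec91]{Bec91}
J.~Beck. An algorithmic approach to the Lov\'asz local lemma I. \emph{Random Structures \& Algorithms}, 2(4):343--365, 1991.

\bibitem[BDR21]{BDR21}
G.~Bodwin, M.~Dinitz, and C.~Robelle. Optimal vertex fault-tolerant spanners in polynomial time. In \emph{SODA}, 2021. arXiv:2007.08401.

\bibitem[CCCZ26]{CCCZ26}
K.~Chandrasekaran, C.~Chekuri, Q.~Chen, and W.~Zhu. Improved lower bound for Steiner point removal. arXiv:2610.00177, 2026.

\bibitem[CCLMST24]{CCLMST24}
H.-C.~Chang, J.~Conroy, H.~Le, L.~Milenkovi\'c, S.~Solomon, and C.~Than. Shortcut partitions in minor-free graphs: Steiner point removal, distance oracles, tree covers, and more. In \emph{SODA}, pages 5300--5331, 2024.

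\bibitem[Che18]{Che18}
Y.~K.~Cheung. Steiner point removal: distant terminals don't (really) bother. In \emph{SODA}, pages 1353--1360, 2018.

\bibitem[CT24]{CT24}
Y.~Chen and Z.~Tan. An $\tilde\Omega(\sqrt{\log|T|})$ lower bound for Steiner point removal. In \emph{SODA}, pages 694--698, 2024. arXiv:2310.07862.

\bibitem[CXKR06]{CXKR06}
T.-H.~H.~Chan, D.~Xia, G.~Konjevod, and A.~Richa. A tight lower bound for the Steiner point removal problem on trees. In \emph{APPROX-RANDOM}, pages 70--81, 2006.

\bibitem[Fil18]{Fil18}
A.~Filtser. Steiner point removal with distortion $O(\log k)$. In \emph{SODA}, pages 1361--1373, 2018.

\bibitem[Fil20]{Fil20}
A.~Filtser. Scattering and sparse partitions, and their applications. In \emph{ICALP}, 2020. arXiv:2001.04447.

\bibitem[GP76]{GP76}
F.~W.~Gehring and B.~P.~Palka. Quasiconformally homogeneous domains. \emph{Journal d'Analyse Math\'ematique}, 30:172--199, 1976.

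\bibitem[Gup01]{Gup01}
A.~Gupta. Steiner points in tree metrics don't (really) help. In \emph{SODA}, pages 220--227, 2001.

\bibitem[HSS11]{HSS11}
B.~Haeupler, B.~Saha, and A.~Srinivasan. New constructive aspects of the Lov\'asz local lemma. \emph{Journal of the ACM}, 58(6), 2011. arXiv:1001.1231, Theorems 1.1 and 2.1.

\bibitem[KKN15]{KKN15}
L.~Kamma, R.~Krauthgamer, and H.~L.~Nguyen. Cutting corners cheaply, or how to remove Steiner points. \emph{SIAM Journal on Computing}, 44(4):975--995, 2015.

\bibitem[KNZ14]{KNZ14}
R.~Krauthgamer, H.~L.~Nguyen, and T.~Zondiner. Preserving terminal distances using minors. \emph{SIAM Journal on Discrete Mathematics}, 28(1):127--141, 2014.

\bibitem[MPX13]{MPX13}
G.~L.~Miller, R.~Peng, and S.~C.~Xu. Parallel graph decompositions using random shifts. In \emph{SPAA}, pages 196--203, 2013.

\end{thebibliography}

\end{document}
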